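# Rényi entropies of the Heisenberg chain and the conformal anomaly

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Calabrese–Cardy formula for the spin-½ Heisenberg antiferromagnet at every integer Rényi index $n\ge2$. The ground state entropy of $\ell$ consecutive spins is $\frac16(1+\frac1n)\log\ell+o(\log\ell)$, corresponding to central charge $\mathbf c=1$.

The proof identifies the sewing cocycle of the lattice partition functions with the Brownian loop measure. The cocycle then acts as a sum rule that determines the zero-flux entanglement spectrum of an annulus. This reaches branched covers using only the convergence of the planar loop model to CLE(4).

## 1 Introduction

The purpose of this article is to show that the *central charge* governs the ground state entanglement of an interacting quantum spin chain, as conformal field theory (CFT) predicts (Theorem 1.1). The Rényi entropies are ratios of partition functions on branched covers. We compute them from the *sewing cocycle* of these partition functions (Theorem 1.3). Along the way, we determine the entanglement spectrum of an annulus in the scaling limit (Theorem 1.4).

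### 1.1 The Calabrese–Cardy formula

For even $N$, the Heisenberg Hamiltonian
$$H=\sum_{j\in\mathbb Z/N\mathbb Z}\vec S_j\cdot\vec S_{j+1}\qquad\text{on }(\mathbb C^2)^{\otimes N}$$
has a unique ground state [LM62]. Let $\rho_{\ell,N}$ be its reduced density matrix on $\ell$ consecutive sites, and set
$$S_n(\ell,N)=\frac1{1-n}\log\operatorname{Tr}\rho_{\ell,N}^{\,n}.$$

Following Holzhey, Larsen & Wilczek [HLW94], Calabrese & Cardy [CC04] predicted that $S_n\sim\frac{\mathbf c}6(1+\frac1n)\log\ell$ for a critical chain of central charge $\mathbf c$. The prediction has strong numerical support [VLRK03, CCEN10]. Mathematical results concern chains equivalent to free fermions, through Toeplitz determinants [JK04, KM04], and continuum field theories [LX18]. We know of no proof for an interacting chain.

**Theorem 1.1** (Calabrese–Cardy formula). *For every integer $n\ge2$, as $\ell\to\infty$ and uniformly over even $N\ge2\ell$,*
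$$S_n(\ell,N)=\frac16\Big(1+\frac1n\Big)\log\ell+o(\log\ell).$$

The *single-copy entanglement* is $S_\infty=-\log\|\rho_{\ell,N}\|$. Its asymptotics were predicted in [PZ05, OLEC06]. Since $\frac{n-1}nS_n\le S_\infty\le S_n$, letting $n\to\infty$ confirms that prediction.

**Corollary 1.2.** *In the same limit, $S_\infty(\ell,N)=\frac16\log\ell+o(\log\ell)$.*

We do not treat non-integer indices. For the von Neumann entropy we obtain only $S_1\ge S_2=(\frac14+o(1))\log\ell$, whereas the predicted coefficient is $\frac13$. Our proofs use the recent preprint of Averous, Duminil-Copin, He, Lammers & Manolescu [ADHLM26], whose result is stated as Theorem 2.2.

### 1.2 The sewing cocycle of lattice partition functions

The ground state is described by a model of loops with weight $2$ [BKW76, AN94]. Let $Z(G)$ be its partition function on a domain $G$ (Section 2.1). For disjoint $A,B\subset G$, define
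$$\Omega_G(A,B)=\log\frac{Z(G)\,Z(G\setminus(A\cup B))}{Z(G\setminus A)\,Z(G\setminus B)}.\tag{1.1}$$
This function is symmetric and satisfies the cocycle identity
$$\Omega_G(A,B\cup B')=\Omega_G(A,B)+\Omega_{G\setminus B}(A,B').$$

Our guiding idea comes from Maibach & Peltola [MP26]. They study partition functions through their cocycles under sewing and relate these to symmetric restriction functions. They show that, up to coboundaries, such cocycles depend only on the central charge, with the Brownian loop measure as the model example. Their theorem assumes smoothness and conformal invariance, so on the lattice we identify the cocycle directly. For this, we read (1.1) as a Radon–Nikodym derivative, in the spirit of [LSW03, Dub09].

Fix $M=e^T>1$ and consider the annulus and two opposite sectors,
$$\mathbb A=\{1\le|z|<M\},\qquad\alpha=\mathbb A\cap\{|\arg z+\tfrac\pi2|\le\tfrac\pi4\},\qquad\beta=-\alpha.$$
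A subscript $\delta$ denotes discretization with mesh $\delta$. Orient the loops independently at random, and let $p_\delta$ be the probability that their total winding around the hole of $\mathbb A_\delta$ is zero. Let $\Lambda(\alpha,\beta)$ be the Brownian loop measure [LW04] of the loops in $\mathbb A$ that meet both sectors.

**Theorem 1.3** (Limit of the sewing cocycle). *As $\delta\to0$,*
$$p_\delta\,e^{\Omega_{\mathbb A_\delta}(\alpha_\delta,\beta_\delta)}\longrightarrow e^{\frac12\Lambda(\alpha,\beta)}.$$

### 1.3 The entanglement spectrum of an annulus

Physically, the logarithm in Theorem 1.1 is the Cardy–Peschel contribution [CP88] of two cone points of angle $2\pi n$. For determinants of discrete Laplacians, such contributions were established in [IK20]. In our setting, the obstacle is that no scaling limit is available on a branched cover.

We avoid it by working with operators. The upper half of $\mathbb A_\delta$ defines an operator $\Psi_\delta$ between the zero-flux spin spaces on its two straight sides (Section 4.1). The moments of its singular values are partition functions of the covers of $\mathbb A_\delta$. Boundary CFT predicts these singular values [Läu13, CT16].

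Let $\lambda_1\ge\lambda_2\ge\cdots$ enumerate the numbers
$$\exp\Big(-\frac{\pi^2}T\sum_{k\ge1}kj_k\Big),$$
where $(j_k)$ runs over the finitely supported sequences of nonnegative integers.

**Theorem 1.4** (Entanglement spectrum). *Let $s^\delta=(s_1^\delta\ge s_2^\delta\ge\cdots)$ be the singular values of $\Psi_\delta$. Then $s^\delta/\|s^\delta\|_2\to\lambda/\|\lambda\|_2$ in $\ell^2$ as $\delta\to0$.*

Test vectors built from the Gaussian free field (GFF) bound each singular value from below. The sewing cocycle bounds the sum of their squares from above. The two bounds match, so no further singular values survive in the limit.

### Organization of this article

Section 2 introduces the loop model and collects the results that we use. Section 3 proves the upper bound in Theorem 1.3. Section 4 proves the lower bounds on the singular values and deduces Theorems 1.3 and 1.4. In Section 5, we sew annuli together and prove Theorem 1.1.

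## 2 The loop model

After fixing notation (Section 2.1) and stating the known results (Section 2.2), we prove three preliminary lemmas (Section 2.3). Constants $c,C>0$ never depend on the mesh.

### 2.1 Definitions

Color the vertices of $\mathbb Z^2$ black and white as a checkerboard. The origin may have either color. A *tile* is a unit square, which we identify with the edge joining its two white corners. The same definitions apply on a cylinder of even circumference and on covers branched over lattice vertices. All surfaces that occur have genus zero.

A *domain* $G$ is a finite set of tiles, viewed as a graph on its $v(G)$ white endpoints. In a configuration $\eta\subset G$, the tiles of $\eta$ are *occupied*. All other tiles, including those outside $G$, are *vacant*. With $k(\eta)$ the number of clusters, set
$$Z(G)=\sum_{\eta\subset G}2^{|\eta|}4^{k(\eta)-v(G)},$$
and let $\phi_G$ be the corresponding probability measure. It is the critical random-cluster measure with $q=4$ and free boundary conditions.

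We use the following standard facts [Gri06].

- $\phi_G$ satisfies the FKG inequality and is stochastically increasing in $G$.
- $\phi_G(A\text{ vacant})=Z(G\setminus A)/Z(G)$, and the conditional law given this event is $\phi_{G\setminus A}$.
- $Z$ is multiplicative over vertex-disjoint unions.

A *black path* consists of black diagonals of vacant tiles. No occupied path can cross it.

The clusters are bounded by disjoint simple *loops* through the midpoints of tile sides. Each cluster has an outer boundary and one further loop for each hole. By Euler's formula there are $2k(\eta)+|\eta|-v(G)$ loops. Hence
$$2^{v(G)}Z(G)=\#\{\text{configurations with an orientation of every loop}\}.\tag{2.1}$$
We orient the loops independently and uniformly. The arrows on the tile sides then form the six-vertex model with weights $(1,1,2)$.

For $D\subset\mathbb C$, let $D_\delta$ be the set of tiles with center in $\delta^{-1}D$. Configurations on $D_\delta$ are rescaled by $\delta$.

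### 2.2 Known results

**Theorem 2.1** ([DST17]). *A rectangle of fixed shape is crossed lengthwise by a black path with probability bounded below. The bound is uniform in its size and in the boundary conditions on a concentric rectangle twice as large. The same holds for occupied paths.*

Removing tiles only helps black paths. By FKG, any event ensured by boundedly many such black crossings therefore has probability at least $c$, in every domain. This remains true conditionally on the tiles away from the rectangles, and on covers if the rectangles stay away from the branch points. We refer to this as RSW.

**Theorem 2.2** ([ADHLM26]). *Let $D$ be a bounded Jordan domain with piecewise smooth boundary. The loops of $\phi_{D_\delta}$ converge in law to nested CLE(4) in $D$, in the sense that the macroscopic loops converge as curves.*

We need this only for discs and annular sectors.

The *loop soup* in $D$ is the Poisson process whose intensity is one half of the Brownian loop measure. Its law is denoted $\mathbf P_D$. Give the loops of nested CLE(4) independent uniform signs. The *outer label* of a loop is the sum of the signs of the loops that strictly surround it.

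**Theorem 2.3.** *Let $D$ be as in Theorem 2.2.*

1. *The outermost CLE(4) loops have the law of the outer boundaries of the outermost loop soup clusters. The loops are simple, disjoint, of zero area, and avoid $\partial D$. Only finitely many exceed any given diameter* [SW12].
2. *The signed sum of the indicators of the loop interiors is a constant multiple of the Dirichlet GFF (Miller & Sheffield; see* [ASW19]*).*
3. *The loops around a given point with outer label $0$ have the law of the outer boundaries of all the loop soup clusters around that point* [ALS20, ALS23].

Item 3 expresses the following fact. Iterating CLE(4) inside an outermost loop until the label returns to $0$ produces a first passage set, and this set is the loop soup cluster.

### 2.3 Restriction covariance, loop counts, and heights

**Lemma 2.4.** *The cocycle $\Omega_G(A,B)$ is nonnegative and increasing in $B$. Let $Y$ be a set of vertices containing the endpoints of $A$, and let $E$ be the event that no cluster meets both $B$ and $Y$. Then*
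$$\Omega_G(A,B)\le\log\frac{\phi_{G\setminus A}(E)}{\phi_G(E)}\le-\log\phi_G(E).$$

*Proof.* We have $e^{\Omega_G(A,B)}=\phi_{G\setminus B}(A\text{ vacant})/\phi_G(A\text{ vacant})$, so the first claim follows from monotonicity.

Reveal all tiles that have an endpoint in a cluster meeting $B$. Consider an outcome in $E$, with revealed set $K\supset B$. It is disjoint from $A$. Its probabilities in $G$ and in $G\setminus A$ are
$$w\,\frac{Z(G\setminus K)}{Z(G)}\qquad\text{and}\qquad w\,\frac{Z(G\setminus(A\cup K))}{Z(G\setminus A)},$$
with the same weight $w$. The ratio of the second to the first is $e^{\Omega_G(A,K)}\ge e^{\Omega_G(A,B)}$. Sum over the outcomes. ∎

**Lemma 2.5.** *Let $G$ be a domain in the plane, with $o$ any point, or in the $n$-fold cover branched at $o$. The number of loops that surround $o$ and have maximal distance from $o$ in $(R/2,R]$ has a geometric tail, uniformly in $G$, $o$ and $R$.*

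*Proof.* The claim is trivial for $R$ of the order of the mesh. Otherwise, reveal the loops around $o$ from the outside in. Every second one bounds a hole of a cluster. Given such a loop, the configuration inside it has law $\phi_{G'}$ for a subdomain $G'$.

Regard the tiles outside $G'$ as vacant. By RSW, with probability at least $c$ there is a black circuit around $o$ at distance between $R/4$ and $R/2$, joined by a black path to distance $R$. In that case, no later loop around $o$ reaches beyond $R/2$. ∎

The *height function* $h_\delta$ is the sum of the indicators of the loop interiors, with signs given by the orientations. Write $(h_\delta,f)=\int h_\delta f$.

**Lemma 2.6.** *Let $D$ be as in Theorem 2.2. Under $\phi_{D_\delta}$, the variables $(h_\delta,f)$, for bounded measurable $f$ on $D$, converge jointly in law to those of a fixed nonzero multiple of the Dirichlet GFF.*

*Proof.* The contribution of the loops of diameter greater than $\varepsilon$ converges by Theorem 2.2. By Lemma 2.5, the expected number of smaller loops surrounding both $x$ and $y$ is at most $C(1+\log(\varepsilon/|x-y|))$ if $|x-y|\le\varepsilon$, and zero otherwise. The signs are independent, so the smaller loops contribute a variance of at most $C\|f\|_\infty^2\varepsilon^2$. By Fatou's lemma, the same bound holds for CLE(4). Let $\varepsilon\to0$ and apply Theorem 2.3(2). ∎

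## 3 Upper bound on the sewing cocycle

In this section, we prove half of Theorem 1.3. Since the annulus is not simply connected, we realize its hole as a loop in a disc (Section 3.1). We then compare two loop soups (Section 3.2).

Write $G=\mathbb A_\delta$ and $U=\mathbb A\setminus\alpha$. Let $\mathcal N$ be the number of clusters surrounding the hole. Exactly $2\mathcal N$ loops surround it, so
$$p_\delta=\phi_G[b(\mathcal N)],\qquad b(k)=4^{-k}\binom{2k}k.$$

**Proposition 3.1.** *We have $\displaystyle\limsup_{\delta\to0}p_\delta\,e^{\Omega_G(\alpha_\delta,\beta_\delta)}\le e^{\frac12\Lambda(\alpha,\beta)}$.*

Fix sectors $\beta\subset\beta_1\subset\beta_2$ of $\mathbb A$, centered on the positive imaginary axis, with half-openings $\frac\pi4<t_1<t_2<\frac\pi3$. Let $E$ be the event that no cluster meets both $\beta_1$ and $\mathbb A\setminus\beta_2$. For loop soups, we take the closures of all three sets in this definition.

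The event $E$ is decreasing, and it can be read off from the outer boundaries of the clusters. It forces $\mathcal N=0$. Hence, by RSW,
$$p_\delta\ge\phi_G(E)\ge c.\tag{3.1}$$

### 3.1 The hole as a loop

**Lemma 3.2.** *Let $\kappa=\kappa(\varrho,\varepsilon,\delta)$ be the $\phi_G$-probability that a cluster of diameter at least $\varrho$ comes within $3\varepsilon$ of the unit circle. For small fixed $\varrho>0$, we have $\lim_{\varepsilon\to0}\limsup_{\delta\to0}\kappa=0$.*

*Proof.* Let $W$ be the $\varrho$-neighborhood of the upper unit half-circle. Let $F$ be the event that an occupied path in $W$ of diameter at least $\varrho/3$ comes within $3\varepsilon$ of the circle. By symmetry, $\kappa\le2\phi_G(F)$.

Let $F'$ be the event that no cluster meets both $\alpha$ and $W$. By RSW, $\phi_G(F'\mid F)\ge c$. Reveal the clusters meeting $\alpha$. What remains is a subdomain of $U_\delta$, and $F$ is increasing. Therefore
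$$c\,\phi_G(F)\le\phi_G(F\cap F')\le\phi_{U_\delta}(F).$$
Now apply Theorem 2.2 in $U$. The claim follows because the CLE(4) loops avoid $\partial U$ and only finitely many are large. ∎

**Lemma 3.3.** *We have $\displaystyle\liminf_{\delta\to0}\phi_G(E)/p_\delta\ge\mathbf P_{\mathbb A}(E)$.*

*Proof.* Let $D=\{|z|<M\}$. For $0<\varepsilon'<\varepsilon$, let $\mathcal T$ be the set of loops in $\{1+\varepsilon'<|z|<1+\varepsilon\}$ that surround the origin. Choose these radii outside a countable set, so that almost surely no CLE(4) loop in $D$ has minimal or maximal modulus equal to one of them.

*Step 1: comparison on the lattice.* For $\gamma\in\mathcal T$, let $\pi(\gamma)$ be the $\phi_{D_\delta}$-probability that $\gamma$ is the outer boundary of a cluster. Let $G_\gamma$ consist of the tiles of $D_\delta$ with both endpoints outside $\gamma$. Given that $\gamma$ is such a boundary, the configuration on $G_\gamma$ has law $\phi_{G_\gamma}$. Define
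$$m_1^\delta=\sum_{\gamma\in\mathcal T}\pi(\gamma)\,\phi_{G_\gamma}(E),\qquad m_0^\delta=\sum_{\gamma\in\mathcal T}\pi(\gamma)\,\phi_{G_\gamma}[b(\mathcal N)].$$

We have $G_\gamma\subset G$, and $G\setminus G_\gamma$ lies within $3\varepsilon$ of the unit circle. Take the usual increasing coupling of $\phi_{G_\gamma}$ and $\phi_G$, obtained by revealing the $\phi_G$-clusters that meet $G\setminus G_\gamma$. The two configurations agree away from these clusters.

Except with probability $\kappa$, they therefore have the same clusters of diameter at least $\varrho$. For small $\varrho$, these clusters determine $E$ and $\mathcal N$. Consequently, whenever $\kappa<p_\delta$,
$$\frac{m_1^\delta}{m_0^\delta}\le\frac{\phi_G(E)+\kappa}{p_\delta-\kappa}.\tag{3.2}$$

*Step 2: passage to the limit.* The number $m_0^\delta$ is the expected number of loops in $\mathcal T$ with outer label $0$. By Theorem 2.2 and the uniform integrability from Lemma 2.5, it converges to the same expectation $m_0$ for CLE(4). By Theorem 2.3(3), $m_0$ is the expected number of loop soup clusters in $D$ with outer boundary in $\mathcal T$.

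Moreover, $m_0>0$. Indeed, by Theorem 2.1, with probability bounded below there is an occupied circuit in the thin annulus, surrounded within it by a black circuit that is joined to $\partial D$ by a black path.

The number $m_1^\delta$ is the expected number of loops $\gamma\in\mathcal T$ such that no loop outside $\gamma$ meets both $\beta_1$ and $\mathbb A\setminus\beta_2$. With closed sectors, this condition is stable under small perturbations of a CLE(4) configuration. By Fatou's lemma, $\liminf m_1^\delta\ge m_1$, where $m_1$ is the corresponding expectation for CLE(4).

*Step 3: the loop soup.* Enumerate from the inside out the loop soup clusters with outer boundary in $\mathcal T$, and call these boundaries $\gamma_1,\gamma_2,\dots$. The event that $\gamma_j$ and its interior lie in the interior of a given closed set depends only on the Brownian loops meeting that set. By the strong Markov property of Poisson processes, the loops outside $\gamma_j$ thus form a loop soup in its exterior (compare [SW12, QW19]).

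This exterior is contained in $\mathbb A$. So the soup outside $\gamma_j$ satisfies $E$ with conditional probability at least $\mathbf P_{\mathbb A}(E)$. In that case no cluster surrounds $\gamma_j$, and $\gamma_j$ is counted in $m_1$ by Theorem 2.3(1). Summing over $j$ gives
$$m_1\ge m_0\,\mathbf P_{\mathbb A}(E).$$

Let $\delta\to0$ and then $\varepsilon\to0$ in (3.2). The claim follows from (3.1) and Lemma 3.2. ∎

### 3.2 Comparison of loop soups

*Proof of Proposition 3.1.* Choose $t_1,t_2$ outside a countable set, so that almost surely no CLE(4) loop in $U$ has its minimal or maximal argument on a side of $\beta_1$ or $\beta_2$. Then $\phi_{U_\delta}(E)\to\mathbf P_U(E)$ by Theorems 2.2 and 2.3(1). This limit is positive by RSW.

The soup in $\mathbb A$ is obtained from the soup in $U$ by adding the loops that meet $\alpha$. With probability $e^{-\Lambda(\alpha,\beta_2)/2}$, none of them meets $\beta_2$.

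Suppose that this happens and that $E$ holds in $U$. The new loops can only merge clusters that reach outside $\beta_2$. Those clusters stay a positive distance from $\beta_1$, since only finitely many outermost clusters are large. So $E$ still holds, and
$$\mathbf P_{\mathbb A}(E)\ge e^{-\Lambda(\alpha,\beta_2)/2}\,\mathbf P_U(E).$$

Apply Lemma 2.4 with $A=\alpha_\delta$ and $B=(\beta_1)_\delta\supset\beta_\delta$. Together with Lemma 3.3, this gives
$$\limsup_{\delta\to0}p_\delta\,e^{\Omega_G(\alpha_\delta,\beta_\delta)}\le\limsup_{\delta\to0}\frac{p_\delta\,\phi_{U_\delta}(E)}{\phi_G(E)}\le\frac{\mathbf P_U(E)}{\mathbf P_{\mathbb A}(E)}\le e^{\frac12\Lambda(\alpha,\beta_2)}.$$
Finally, let $t_2\downarrow\frac\pi4$. ∎

## 4 The half-annulus operator

We define $\Psi_\delta$ (Section 4.1) and bound its singular values from below (Section 4.2). The inner products used here come from reflection, as in [OS73]. We then compare the result with Proposition 3.1 (Section 4.3).

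### 4.1 Amplitudes

Consider a domain lying on one side of the real axis. Let $X$ be a set of white vertices on the axis that contains all of the domain's endpoints there. The axis cuts the loops into arcs ending on the $2|X|$ tile sides adjacent to $X$.

The *amplitude* of the domain is a vector in $(\mathbb C^2)^{\otimes2|X|}$. Its entry at an arrow pattern $\sigma$ is the number of oriented configurations inducing $\sigma$. We multiply it by $2^{-1/2}$ for each vertex of $X$, and by $2^{-1}$ for each other vertex of the domain.

By (2.1), gluing domains and contracting their amplitudes gives $Z$ of the glued domain. A domain and its mirror image in the axis have the same amplitude, as one sees by reflecting and reversing all arrows. This operation also preserves heights.

The amplitude of the upper half of $\mathbb A_\delta$ is a matrix from the arrows on the positive axis to those on the negative axis. It vanishes unless the two net fluxes are opposite. Let $\Psi_\delta$ be its block of zero flux.

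The flux through a ray is the total winding of the loops. Hence, for the connected $n$-fold cover $G^{(n)}$ of $G=\mathbb A_\delta$,
$$\sum_i(s_i^\delta)^{2n}=\operatorname{Tr}(\Psi_\delta^*\Psi_\delta)^n=Z(G^{(n)})\;\phi_{G^{(n)}}[b(\mathcal N)].\tag{4.1}$$

Let $Q=\mathbb A\cap\{|\arg z|<\frac\pi4\}$ and $x_i^\delta=s_i^\delta\,Z(Q_\delta)/Z(U_\delta)$. The domain $G\setminus\beta_\delta$ is a mirror image of $U_\delta$. The domain $G\setminus(\alpha_\delta\cup\beta_\delta)$ consists of two disjoint copies of $Q_\delta$. So (4.1) with $n=1$ gives the sum rule
$$\sum_i(x_i^\delta)^2=p_\delta\,e^{\Omega_G(\alpha_\delta,\beta_\delta)}.\tag{4.2}$$

### 4.2 Test vectors

Set
$$\omega_k=\frac{\pi k}T,\qquad\theta_k=\Big(\frac{1-e^{-3\pi\omega_k}}{1-e^{-\pi\omega_k}}\Big)^{1/2},\qquad\theta=\prod_{k\ge1}\theta_k.$$

**Proposition 4.1.** *For every $i$, we have $\liminf_{\delta\to0}x_i^\delta\ge\theta\lambda_i$.*

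*Proof.* Call the lower half of $Q$ the *cap*. Heights in the cap are determined by its arrows, because they can be computed along paths from infinity in the lower half-plane.

For bounded real $f$ on the cap, let $v_f$ be the amplitude of the cap with each configuration weighted by $e^{i(h_\delta,f)}$. It has zero flux. Let $w_f$ be its mirror image under the negative axis, and let $f^\vee$ and $f^\dagger$ be the reflections of $f$ in the real and imaginary axes. Gluing gives
$$\langle v_f,v_g\rangle=\langle w_f,w_g\rangle=Z(Q_\delta)\,\phi_{Q_\delta}\big[e^{i(h_\delta,\,g-f^\vee)}\big],$$
$$\langle w_f,\Psi_\delta v_g\rangle=Z(U_\delta)\,\phi_{U_\delta}\big[e^{i(h_\delta,\,g-f^\dagger)}\big].$$
Both $Q$ and $U$ are simply connected, so both expectations converge by Lemma 2.6.

To compute the limits, write $z=e^{s+it}$ and $a=\frac\pi4$. Then $Q$ and $U$ become rectangles with $0<s<T$. The range of $t$ is $(-a,a)$ for $Q$ and $(-a,\pi+a)$ for $U$. Up to a constant factor, the limiting field is
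$$\sum_{k\ge1}X_k(t)\sqrt{2/T}\,\sin(\omega_ks).$$
The $X_k$ are independent centered Gaussian processes, and the covariance of $X_k$ is the Dirichlet Green function of $\omega_k^2-\partial_t^2$.

Choose $f_k$ so that its pairing with the field is $\int_{-a}^0X_k(t)\,dt$. By the Markov property, this integral equals $u_kX_k(0)+Y_k$. Here $u_k>0$, and $Y_k$ is independent of $X_k$ on $t\ge0$. Neither $u_k$ nor the law of $Y_k$ depends on the choice between $Q$ and $U$. The same holds for the reflected caps.

Fix $m$ and take $f=\sum_{k\le m}\xi_kf_k$ and $g=\sum_{k\le m}\xi_k'f_k$. Up to positive normalizations of the vectors, the two limits are
$$\mathbb E_Q\big[\overline{F_\xi(X(0))}\,F_{\xi'}(X(0))\big]\qquad\text{and}\qquad\mathbb E_U\big[\overline{F_\xi(X(\pi))}\,F_{\xi'}(X(0))\big],$$
where $F_\xi(x)=\exp(i\sum_{k\le m}\xi_ku_kx_k)$.

The functions $F_\xi$ are linearly independent and span a dense subspace of the $L^2$ space given by the first form. Compress $\Psi_\delta$ to finitely many test vectors and use the min–max principle. It follows that $\liminf x_i^\delta$ is at least the $i$-th singular value of the second form relative to the first.

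Both forms are tensor products over $k\le m$. For one mode of frequency $\omega$, let $K_t(x,y)$ be the kernel of $e^{-t\mathcal H}$, where $\mathcal H=\frac12(-\partial_x^2+\omega^2x^2)$. In $Q$, the density of $X(0)$ is $K_a(0,x)^2/K_{2a}(0,0)$. In $U$, the density of $(X(0),X(\pi))$ is
$$K_a(0,x)\,K_\pi(x,y)\,K_a(y,0)\big/K_{\pi+2a}(0,0).$$
The unitary map $F\mapsto F\,K_a(0,\cdot)/\sqrt{K_{2a}(0,0)}$ onto $L^2(\mathbb R)$ turns the second form into the operator
$$\frac{K_{2a}(0,0)}{K_{\pi+2a}(0,0)}\,e^{-\pi\mathcal H}.$$

We have $K_t(0,0)^2=\omega/(2\pi\sinh\omega t)$, and $\mathcal H$ has eigenvalues $\omega(j+\frac12)$ for $j\ge0$. For $\omega=\omega_k$, the singular values are therefore $\theta_ke^{-\pi\omega_kj}$. Take the product over $k\le m$ and let $m\to\infty$. ∎

### 4.3 The two bounds match

**Lemma 4.2.** *We have $e^{\frac12\Lambda(\alpha,\beta)}=\theta^2\sum_i\lambda_i^2$.*

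*Proof.* By conformal invariance, we may compute on the flat cylinder with coordinates $(s,t)$. By inclusion–exclusion,
$$\Lambda(\alpha,\beta)=\int_0^\infty\big(\operatorname{Tr}e^{u\Delta_{\mathbb A}}+2\operatorname{Tr}e^{u\Delta_Q}-2\operatorname{Tr}e^{u\Delta_U}\big)\frac{du}u,$$
with Dirichlet boundary conditions.

Each trace is $\sum_ke^{-u\omega_k^2}$ times an angular trace. Put
$$\vartheta_L(u)=\frac L{\sqrt{4\pi u}}\sum_{j\in\mathbb Z}e^{-L^2j^2/4u}.$$
The angular traces for $\mathbb A$, $Q$ and $U$ are $\vartheta_{2\pi}$, $\frac12(\vartheta_\pi-1)$ and $\frac12(\vartheta_{3\pi}-1)$. They combine to $\vartheta_{2\pi}+\vartheta_\pi-\vartheta_{3\pi}$, in which the terms with $j=0$ cancel.

For $j\ne0$,
$$\int_0^\infty e^{-u\omega^2}\frac L{\sqrt{4\pi u}}\,e^{-L^2j^2/4u}\,\frac{du}u=\frac{e^{-L|j|\omega}}{|j|}.$$
Summing over $j$ and $k$ gives
$$e^{\frac12\Lambda(\alpha,\beta)}=\prod_{k\ge1}\frac{1-e^{-3\pi\omega_k}}{(1-e^{-\pi\omega_k})(1-e^{-2\pi\omega_k})}.$$
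This is the claim, because $\sum_i\lambda_i^2=\prod_k(1-e^{-2\pi\omega_k})^{-1}$. ∎

*Proof of Theorems 1.3 and 1.4.* By (4.2), Proposition 3.1 and Lemma 4.2,
$$\limsup_{\delta\to0}\|x^\delta\|_2\le\|\theta\lambda\|_2.$$
By Proposition 4.1 and Fatou's lemma, $\liminf\langle x^\delta,\theta\lambda\rangle\ge\|\theta\lambda\|_2^2$. Hence $x^\delta\to\theta\lambda$ in $\ell^2$. Normalizing gives Theorem 1.4, and (4.2) gives Theorem 1.3. ∎

## 5 Branched covers

We now assemble the branched cover from pieces: first annuli and discs (Section 5.1), then the cylinder that describes the spin chain (Section 5.2).

Fix an integer $n\ge2$. Constants may depend on $n$. For a domain $G$ with preimage $G^{(n)}$ in the relevant $n$-fold cover, set
$$\Delta(G)=\log Z(G^{(n)})-n\log Z(G),\qquad\nu=\frac1{12}\Big(n-\frac1n\Big).$$

### 5.1 Annuli and discs

In unscaled coordinates, let $A(r,R)$ be the set of tiles whose center is at distance in $[r,R)$ from a given branch point.

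**Proposition 5.1.** *For $M\ge2$,*
$$\limsup_{r\to\infty}\big|\Delta(A(r,Mr))+\nu\log M\big|\le C\log(2+\log M),$$
*where $C$ does not depend on $M$.*

*Proof.* We have $b(k)\ge\frac12(1+k)^{-1/2}$. By Lemma 2.5, the mean of $\mathcal N$ is at most $C(1+T)$, both on the annulus and on its cover. By Jensen's inequality, the mean of $b(\mathcal N)$ thus lies between $c(1+T)^{-1/2}$ and $1$.

So (4.1) and Theorem 1.4 show that, for large $r$,
$$\Delta(A(r,Mr))=\log\sum_i\lambda_i^{2n}-n\log\sum_i\lambda_i^2+O(\log(2+T)).$$
Comparison with an integral gives, for $j\in\{1,n\}$,
$$\log\sum_i\lambda_i^{2j}=-\sum_{k\ge1}\log\big(1-e^{-2j\pi^2k/T}\big)=\frac T{12j}+O(\log(2+T)).$$
The claim follows. ∎

Suppose that $G$ contains $A(0,2r)$, with no other branch point in this disc. Apply Lemma 2.4 to the sets $A(0,r)$ and $G\setminus A(0,2r)$. By RSW, a black circuit separates them with probability at least $c$, both in $G$ and in $G^{(n)}$. Both cocycles are therefore bounded, which yields the sewing formula
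$$\Delta(G)=\Delta(G\setminus A(0,r))+\Delta(A(0,2r))-\Delta(A(r,2r))+O(1).\tag{5.1}$$
The error is uniform in $G$ and in large $r$.

**Proposition 5.2.** *As $R\to\infty$, we have $\Delta(A(0,R))=-\nu\log R+o(\log R)$.*

*Proof.* Apply (5.1) to $G=A(0,2Mr)$. By Proposition 5.1, for all $r\ge r_0(M)$,
$$\Delta(A(0,2Mr))-\Delta(A(0,2r))=-\nu\log M+O(\log(2+\log M)).$$
Iterate from radius $R$ down to a radius in $[2r_0,2Mr_0)$, where only finitely many domains occur. This gives
$$\limsup_{R\to\infty}\Big|\frac{\Delta(A(0,R))}{\log R}+\nu\Big|\le C\,\frac{\log(2+\log M)}{\log M}.$$
Let $M\to\infty$. ∎

### 5.2 The spin chain

*Proof of Theorem 1.1.* Conjugate $H$ by $\sigma^z$ at every second site. This leaves the entropies unchanged. Afterwards, the ground state $\psi$ is the unique eigenvector with positive entries in the sector of zero magnetization [LM62].

The conjugated Hamiltonian commutes with the row transfer matrix $V$ of the six-vertex model with weights $(1,1,2)$ [Bax82]. The matrix $V$ is primitive on this sector, so its Perron–Frobenius vector is $\psi$.

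Let $G_m$ consist of the tiles in $(\mathbb R/N\mathbb Z)\times[-m,m]$. The amplitude of its upper half is $V^m$ applied to one of two nonnegative vectors of zero magnetization. After normalization, it converges to $\psi$ as $m\to\infty$.

The trace $\operatorname{Tr}\rho_{\ell,N}^{\,n}$ contracts $2n$ copies of $\psi$. This glues $2n$ half-cylinders into the cyclic $n$-fold cover branched at $0$ and $\ell$, which has genus zero. If $w\le2$ of the branch points are white, then $v(G_m^{(n)})=nv(G_m)-(n-1)w$. By (2.1),
$$\log\operatorname{Tr}\rho_{\ell,N}^{\,n}=\lim_{m\to\infty}\Delta(G_m)-(n-1)w\log2.\tag{5.2}$$

Set $r=\ell/20$ and take $m\ge\ell$. Let $G'$ be $G_m$ with the discs of radius $r$ around both branch points removed. Apply (5.1) at each branch point. By Propositions 5.1 and 5.2,
$$\Delta(G_m)=\Delta(G')-2\nu\log\ell+o(\log\ell),\tag{5.3}$$
uniformly in $m$ and $N\ge2\ell$. It remains to show that $\Delta(G')$ is bounded.

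Let $A$ consist of the tiles of $G'$ with a side on the segment $[0,\ell]$. Let $A'$ consist of the tiles of $G'$ with center in $(0,\ell)\times(-r/2,r/2)$, and set $B=G'\setminus A'$.

The cover is trivial over each of $G'\setminus A$, $A'$ and $A'\setminus A$. Hence $\Delta$ vanishes on these three domains, and (1.1) gives
$$\Delta(G')=\Omega_{G'^{(n)}}(A^{(n)},B^{(n)})-n\,\Omega_{G'}(A,B).$$

The rectangle $[r/4,\ell-r/4]\times[r/8,r/4]$ and its mirror image in the real axis both end inside the removed discs. Black crossings of these two rectangles therefore separate $A$ from $B$. Likewise, crossings of their $2n$ lifts separate $A^{(n)}$ from $B^{(n)}$.

By RSW and Lemma 2.4, both cocycles are bounded. So $\Delta(G')=O(1)$, and (5.2) and (5.3) give
$$\log\operatorname{Tr}\rho_{\ell,N}^{\,n}=-\frac16\Big(n-\frac1n\Big)\log\ell+o(\log\ell).$$
Dividing by $1-n$ completes the proof. ∎
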